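\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\wet}{wet}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}

\title{Splitting along flat area-minimizing surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete $3$-manifold with non-negative scalar curvature is flat as soon as it contains a homologically area-minimizing surface whose induced metric is flat. For cylinders, this answers a question of O.~Chodosh, M.~Eichmair, and V.~Moraru \cite{CEM}, whose splitting theorem requires the cylinder to be absolutely area-minimizing or incompressible. For planes, it gives a splitting theorem with no hypothesis on the ambient manifold at infinity.
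\end{abstract}

\maketitle

\section{Introduction}

Consider a complete Riemannian $3$-manifold $(M,g)$ with scalar curvature $R \geq 0$. Here and below, $3$-manifolds are connected and orientable. By the work of D.~Fischer-Colbrie and R.~Schoen \cite{FCS}, spheres, tori, cylinders, and planes are the only orientable surfaces that can be complete and area-minimizing in $(M,g)$. It is natural to ask which of these surfaces force $(M,g)$ to be flat. M.~Cai and G.~Galloway \cite{CG} have shown that tori do. O.~Chodosh, M.~Eichmair, and V.~Moraru \cite[Theorem 1.1]{CEM} have shown that \emph{absolutely} area-minimizing cylinders do. For \emph{homologically} area-minimizing cylinders, they reach this conclusion under the additional hypothesis of incompressibility, and they leave open whether this hypothesis is needed; see Theorem 3.2 and Remark 3.3 in \cite{CEM}. We show that it is not, and we also determine which planes force flatness.

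\begin{theorem} \label{thm:main}
Suppose that $(M,g)$ is a complete Riemannian $3$-manifold with $R \geq 0$ and that $S \subset M$ is a connected, oriented, properly embedded surface without boundary that is homologically area-minimizing. Each of the following conditions implies that $(M,g)$ is flat.
\begin{enumerate}[(a)]
\item $S$ is homeomorphic to the cylinder.
\item The induced metric on $S$ is flat.
\item The intrinsic balls $B^S_r$ about a point of $S$ satisfy $\liminf_{r \to \infty} \area(B^S_r)/(\pi r^2) \geq 1$.
\end{enumerate}
In each case, the normal exponential map $S \times \R \to M$ is a Riemannian covering.
\end{theorem}

Absolutely area-minimizing surfaces are homologically area-minimizing, so (a) contains both splitting theorems of \cite{CEM}. Conditions (a) and (c) each imply (b), and (b) is also necessary for $(M,g)$ to be flat \cite{FCS}. The constant in (c) is sharp. Indeed, if $S$ is a convex smoothing of a flat cone of angle $2\pi\alpha < 2\pi$, then $S \times \{0\}$ is area-minimizing in $S \times \R$ and has area ratio $\alpha$ at infinity. When $\alpha > 1/2$, this product also contains properly embedded, flat, stable minimal planes. Thus stability alone is not enough.

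The closest earlier result for planes that we know is due to A.~Carlotto, O.~Chodosh, and M.~Eichmair \cite[Theorem 1.6]{CCE}. It says that an \emph{asymptotically flat} $3$-manifold with $R \geq 0$ that contains an unbounded area-minimizing boundary is Euclidean. In (c), the hypothesis at infinity concerns the surface alone. The theorem of \cite{CEM} has been extended in other directions by H.~Hong and G.~Wang \cite{HW}, who treat half-cylinders and strips with free boundary, and by X.~Chai and Y.~Sun \cite{CS}, who treat spectral scalar curvature; see also the work of J.~Chen and H.~Hong \cite{CH}.

Our proof uses only one side of $S$ and gives the following result.

\begin{theorem} \label{thm:boundary}
Suppose that $(N,g)$ is a complete Riemannian $3$-manifold with $R \geq 0$ and weakly mean-convex boundary. Let $S$ be a component of $\partial N$ that is isometric to a flat plane or a flat cylinder. If
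\begin{equation} \label{eq:minimizing}
\area(\partial^* \Omega \cap S) \leq \area(\partial^* \Omega \setminus S)
\end{equation}
for every bounded set $\Omega \subset N$ of finite perimeter, then $(N,g)$ is flat.
\end{theorem}

The method of \cite{CEM}, which goes back to M.~Anderson and L.~Rodr\'iguez \cite{AR}, G.~Liu \cite{Liu}, and \cite{CCE}, is to perturb the metric so that a new minimizing surface detaches from $S$. We do the same. The difficulty is that the new surface may be a plane, and stable planes are compatible with positive scalar curvature. In \cite{CEM}, planes are excluded by an area comparison or by incompressibility. Neither is available here. When $S$ is itself a plane, there is no hope of excluding them at all.

We study instead sets that minimize the capillary energy with contact angle $\arccos \sigma$ along $S$, and the area $V(\sigma)$ that they wet. Stability gives a lower bound for $V'$ in terms of the length of the contact line. We take this idea from the work of M.~Eichmair and T.~Koerber \cite{EK} on asymptotically flat support surfaces in $\R^3$; see also the work of C.~Li \cite{Li}. We have no barriers at infinity, so our capillary surfaces may be non-compact and minimizing sequences may lose energy at infinity. In Section \ref{sec:capillary}, we prove a version of the inequality that allows for this.

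If $S$ is a plane, the isoperimetric inequality turns this bound into $(1-\sigma^2) V' \geq 2V$. On the other hand, \eqref{eq:minimizing} makes $V$ integrable on $(0,1)$. These statements are incompatible. Consequently, some capillary surfaces must enter the small ball where the perturbation has made the scalar curvature negative. In the limit, we obtain flat totally geodesic surfaces through a dense set of points.

If $S$ is a cylinder, the same bound shows that disks which compress $S$ cannot have small area. We then cut \emph{across} the thin region between $S$ and the detached surface, using a free boundary $\mu$-bubble. This bubble is too small to contain a compressing disk, and it follows that the region is flat. The topology of the detached surface plays no role in the argument.

The classes of minimizers that we use and their standard properties are collected in Appendix \ref{sec:minimizers}.

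\section{Tools}

We compute the second fundamental form $\II$ and the mean curvature $H$ of the boundary of a $3$-manifold with respect to the outward normal $n$, so that weak mean-convexity means $H \geq 0$. Let $\Sigma$ be a surface with Gauss curvature $K$ whose boundary has geodesic curvature $\kappa$. For compactly supported Lipschitz functions $f$, let
\[
G(f) = \int_\Sigma \big( |\nabla f|^2 + K f^2 \big) + \int_{\partial \Sigma} \kappa f^2.
\]
If $\Sigma$ is a minimal surface with unit normal $\nu$ and second fundamental form $A$, we abbreviate
\begin{equation} \label{eq:Gauss}
P = \Ric(\nu,\nu) + |A|^2 = \tfrac12 (R + |A|^2) - K.
\end{equation}

The following estimate goes back to A.~Pogorelov \cite{Pogorelov}. In this form, it is contained in the work of P.~B\'erard and P.~Castillon \cite[Lemma 2.3]{BC}.

\begin{lemma} \label{lem:Pogorelov}
Let $\Sigma$ be a connected, orientable, complete, non-compact surface without boundary and let $d$ be the distance from a point. Let $\xi \in C^2([0,T])$ be non-increasing and convex with $\xi(0) = 1$ and $\xi(T) = 0$, extended by zero. Then
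\[
G(\xi \circ d) \leq 2\pi - \int_{\{d < T\}} \big( (\xi')^2 + 2 \xi \xi'' \big) \circ d.
\]
\end{lemma}

We record two consequences. The first reduces Theorem \ref{thm:main} to case (b).

\begin{lemma} \label{lem:flatsurface}
Let $S$ be a connected, orientable, complete stable minimal surface without boundary in a $3$-manifold with $R \geq 0$. If $S$ satisfies condition (a) or (c) of Theorem \ref{thm:main}, then $S$ is flat.
\end{lemma}

\begin{proof}
By stability and \eqref{eq:Gauss}, the quadratic form $G$ is non-negative. A complete cylinder with this property is flat by \cite[Theorem 1.3]{BC}; cf.~\cite[Lemma 2.3]{CEM}.

Assume (c). Given $\Lambda > 0$, let $\xi(s) = 1 - \Lambda^{-1} \log(1+s)$ on $[0,T]$, where $T = e^\Lambda - 1$. The function $(\xi')^2 + 2\xi\xi'' = (\xi^2)'' - (\xi')^2$ is positive and decreasing. Lemma \ref{lem:Pogorelov}, the layer cake formula, and (c) give
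\[
\limsup_{r \to \infty} G(\xi(d/r)) \leq 2\pi - 2\pi \int_0^T \big( (\xi^2)'' - (\xi')^2 \big) s \, ds = 2\pi \int_0^T (\xi')^2 s \, ds \leq \frac{2\pi}{\Lambda}.
\]
Thus there are $f_j$ with $f_j \to 1$ and $\nabla f_j \to 0$ locally uniformly and $G(f_j) \to 0$. The Cauchy--Schwarz inequality for $G$ gives $\int_S K \varphi = \lim_j G(f_j,\varphi) = 0$ for all $\varphi \in C_c^\infty(S)$.
\end{proof}

The second takes the place of the Gauss--Bonnet theorem for non-compact capillary surfaces.

\begin{lemma} \label{lem:test}
Let $\Sigma$ be a connected, orientable, complete surface with non-empty boundary. There are compactly supported Lipschitz functions $f_j : \Sigma \to [0,1]$ such that $f_j \to 1$ and $\nabla f_j \to 0$ locally uniformly and $\limsup_j G(f_j) \leq 2\pi$.
\end{lemma}

\begin{proof}
If $\Sigma$ is compact, take $f_j = 1$. Otherwise, let $\hat\Sigma$ be the double of $\Sigma$ as a Riemann surface. Choose a smooth conformal metric $\gamma_0$ on $\hat\Sigma$ that is invariant under reflection. Write the metric of $\Sigma$ as $e^{2\phi}\gamma_0$ and extend $\phi$ to an even, locally Lipschitz function. By mollification and a partition of unity, there is an even function $\tilde\phi \in C^\infty(\hat\Sigma)$ with $|\phi - \tilde\phi| \leq 1$ and $\int_\Sigma |\nabla(\phi - \tilde\phi)| \leq 1$. The metric $\tilde\gamma = e^{2\tilde\phi}\gamma_0$ is smooth and complete, and $\partial\Sigma$ is geodesic for it.

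Let $d$ be the $\tilde\gamma$-distance from a point of $\partial\Sigma$ and let $f_j = \max\{1 - d/j, 0\}$. Since $f_j$ is even, Lemma \ref{lem:Pogorelov} shows that the form $\tilde G$ of $(\Sigma,\tilde\gamma)$ satisfies $\tilde G(f_j) \leq \pi$. The conformal transformation laws for $K$ and $\kappa$ give
\[
G(f_j) = \tilde G(f_j) + \int_\Sigma \langle \nabla(\phi - \tilde\phi), \nabla f_j^2 \rangle \leq \pi + 2e/j. \qedhere
\]
\end{proof}

We use the isoperimetric inequality in the following form.

\begin{lemma} \label{lem:iso}
Let $S$ be a flat plane or cylinder and let $W \subset S$ be a region with smooth, properly embedded boundary. Assume that the components $\Gamma$ of $\partial W$ are closed and contractible and that $\Lambda = \sum_\Gamma \length(\Gamma)^2$ is finite. Then $W$ or $S \setminus W$ has area at most $\Lambda/4\pi$.
\end{lemma}

\begin{proof}
Each $\Gamma$ bounds a closed disk of area at most $\length(\Gamma)^2/4\pi$ and diameter at most $\sqrt\Lambda$. These disks form a locally finite family, and any two are nested or disjoint. The complement of their union is therefore connected. It misses $\partial W$, so it lies in $W$ or in $S \setminus W$.
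\end{proof}

The next lemma is the perturbation of \cite[Appendix J]{CCE} and \cite[Section 3]{CEM}, with its center moved to an arbitrary point.

\begin{lemma} \label{lem:perturb}
Let $(N,g)$ and $S$ be as in Theorem \ref{thm:boundary}. Let $x_0 \in S$ and $p \in \inte N$. For every sufficiently small open ball $B$ about $p$, there is a smooth function $v : N \to [0,1]$ such that the following hold for the metrics $g_t = (1-tv)^4 g$ with $0 < t < 1$.
\begin{enumerate}[(i)]
\item $\spt v$ is compact, connected, and disjoint from $\partial N \setminus S$, and $v > 0$ on $\bar B \cup \{x_0\}$.
\item $R_{g_t} \geq 0$ on $N \setminus B$ and $R_{g_t}(x_0) > 0$.
\item $H_{g_t} \geq 0$ on $\partial N$ and $H_{g_t}(x_0) > 0$.
\end{enumerate}
For suitable $p$, the support of $v$ lies in any prescribed neighborhood of $x_0$.
\end{lemma}

\begin{proof}
Let $q$ be the point at small distance $r$ from $x_0$ along the normal geodesic. Let $\psi \in C^\infty(N)$ be equal to $4r^2 - \dist(q,\cdot)^2$ on $B_{3r}(q)$ and negative elsewhere. Then $q$ is the only critical point of $\psi$ in $\{\psi \geq 0\}$, and $\partial_n \psi < 0$ on $S \cap \{\psi \geq 0\}$. After composing $\psi$ with a diffeomorphism that has compact support in $\inte N$, we may assume that the critical point is $p$. Let $\bar B \subset \{\psi > 0\} \cap \inte N$. Set $v = e^{-\lambda/\psi}$ where $\psi > 0$ and $v = 0$ elsewhere. For $\lambda$ large,
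\[
\Delta v = \lambda v \psi^{-4} \big( (\lambda - 2\psi) |\nabla\psi|^2 + \psi^2 \Delta\psi \big) > 0 \quad \text{on } \{\psi > 0\} \setminus B.
\]
Now (ii) and (iii) follow from
\begin{equation} \label{eq:conformal}
R_{u^4 g} = u^{-5} (R u - 8 \Delta u) \qquad \text{and} \qquad H_{u^4 g} = u^{-3} (H u + 4 \partial_n u).
\end{equation}
For the last assertion, take $p = q$.
\end{proof}

Finally, we need a criterion for flatness. Its proof adapts the Jacobi field argument of \cite{AR, Liu, CCE} to surfaces that may cross each other.

\begin{lemma} \label{lem:criterion}
Let $(X,g)$ be a Riemannian $3$-manifold without boundary, not necessarily complete, with $R = 0$. If the points that lie on a complete, flat, totally geodesic surface without boundary are dense in $X$, then $(X,g)$ is flat.
\end{lemma}

\begin{proof}
Call such points good. By the Gauss and Codazzi equations, the normal $\nu$ of such a surface lies in the kernel of $\Ric$. Hence $\Ric$ has eigenvalues $\lambda, 0, -\lambda$ at every point. Suppose that $\Ric \neq 0$ at a good point $p$. Near $p$, there is a smooth orthonormal frame $e_1, e_2, e_3$ such that $e_3$ spans the kernel of $\Ric$. If $q$ is good and close to $p$, then
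\[
\Phi_q(y) = \exp_q(y_1 e_1 + y_2 e_2)
\]
is a totally geodesic isometric immersion of $\R^2$. By continuity, the same holds on any given disk in $\R^2$ for all $q$ close enough to $p$.

Differentiate $\Phi_q$ at $q = p$ in the direction $e_3$ and let $f : \R^2 \to \R$ be the normal component of the derivative. Then $f(0) = 1$. Since the second fundamental form vanishes throughout the variation,
\begin{equation} \label{eq:Jacobi}
\nabla^2 f + f \Rm(\cdot,\nu,\nu,\cdot) = 0.
\end{equation}
Taking the trace, we see that $f$ is harmonic. If $f$ has no zero, it is constant. Otherwise, its zeros are not isolated, and the holomorphic function $f_{11} - i f_{12}$ vanishes at each of them by \eqref{eq:Jacobi}. In both cases, $\nabla^2 f = 0$. Thus $\Rm(\cdot,\nu,\nu,\cdot) = 0$ at $p$. Since the surface is flat, $\Ric = 0$ at $p$, a contradiction.
\end{proof}

\section{The wetted area of capillary surfaces} \label{sec:capillary}

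In this section, $(N,g)$ is a complete Riemannian $3$-manifold with weakly mean-convex boundary and with $R \geq 0$ outside a compact set, and $S$ is a component of $\partial N$. As in Appendix \ref{sec:minimizers}, we write $W(\Omega) = \partial^*\Omega \cap S$ and $\Sigma(\Omega) = \partial^*\Omega \setminus S$ for an admissible set $\Omega$.

Fix an admissible set $\Omega_*$ with $a = \area(\Sigma(\Omega_*)) < \infty$ and let $W_* = W(\Omega_*)$. We assume that there is $b \geq 0$ with
\begin{equation} \label{eq:almost}
\area(W(\Omega) \triangle W_*) \leq \area(\Sigma(\Omega)) + b
\end{equation}
for all admissible $\Omega$ such that $\Omega \triangle \Omega_*$ is a bounded subset of $N$. Whenever the areas involved are finite, let
\begin{align*}
\wet(\Omega) &= \area(W(\Omega) \setminus W_*) - \area(W_* \setminus W(\Omega)), \\
F_\sigma(\Omega) &= \area(\Sigma(\Omega)) - \sigma \wet(\Omega).
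\end{align*}

\begin{lemma} \label{lem:family}
There are $\sigma$-minimizers $\Omega_\sigma$, where $\sigma \in [0,1)$, such that $\Omega_\sigma \subset \Omega_{\sigma'}$ for $\sigma \leq \sigma'$ and
\begin{equation} \label{eq:bounds}
\area(W(\Omega_\sigma) \triangle W_*) \leq \frac{a+b}{1-\sigma}, \qquad \area(\Sigma(\Omega_\sigma)) \leq a + \frac{a+b}{1-\sigma}.
\end{equation}
The function $V(\sigma) = \wet(\Omega_\sigma)$ is non-decreasing. If $\Omega_* = \emptyset$, then $\int_0^1 V \leq b$.
\end{lemma}

\begin{proof}
Let $D_j$ be an exhaustion of $N$ by compact sets. For rational $q \in [0,1)$, minimize $F_q$ among admissible sets with $\Omega \triangle \Omega_* \subset D_j$. Let $\Omega_{q,j}$ be a minimizer whose volume in $D_j$ is least. By \eqref{eq:almost} and comparison with $\Omega_*$,
\[
-b \leq (1-q) \area(W(\Omega_{q,j}) \triangle W_*) - b \leq F_q(\Omega_{q,j}) \leq a.
\]
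This gives \eqref{eq:bounds} for $\Omega_{q,j}$. If $q \leq q'$, then \eqref{eq:submodular} and the monotonicity of $\wet$ give
\[
F_q(\Omega_{q,j} \cap \Omega_{q',j}) + F_{q'}(\Omega_{q,j} \cup \Omega_{q',j}) \leq F_q(\Omega_{q,j}) + F_{q'}(\Omega_{q',j}).
\]
Hence the intersection also minimizes $F_q$, so that $\Omega_{q,j} \subset \Omega_{q',j}$.

By Lemma \ref{lem:compactness}, we may pass to a subsequence such that $\Omega_{q,j} \to \Omega_q$ for every rational $q$. For irrational $\sigma$, let $\Omega_\sigma = \bigcup_{q < \sigma} \Omega_q$. By Lemma \ref{lem:compactness} and lower semicontinuity, these nested sets are minimizers and satisfy \eqref{eq:bounds}.

Let $\Omega_* = \emptyset$, so that $a = 0$. For rational $q_0 < \dots < q_m$ in $[0,1)$, minimality gives
\[
\sum_{i=0}^{m-1} (q_{i+1} - q_i) \wet(\Omega_{q_i,j}) \leq \sum_{i=0}^{m-1} \big( F_{q_i}(\Omega_{q_i,j}) - F_{q_{i+1}}(\Omega_{q_{i+1},j}) \big) \leq b.
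\]
By Fatou's lemma, $V(q) \leq \liminf_j \wet(\Omega_{q,j})$. Thus $\int_0^1 V \leq b$.
\end{proof}

We call a component $\Sigma$ of $\Sigma(\Omega_\sigma)$ \emph{exceptional} if $\partial\Sigma \neq \emptyset$ and
\begin{equation} \label{eq:exceptional}
\frac12 \int_\Sigma (R + |A|^2) + 2 \int_\Sigma P \varphi < \int_\Sigma \big( |\nabla\varphi|^2 - P \varphi^2 \big) \quad \text{for all } \varphi \in C_c^\infty(\Sigma \setminus \partial\Sigma).
\end{equation}
The first integral is defined in $(-\infty,\infty]$ because $\Sigma$ is properly embedded. The choice $\varphi = 0$ shows that an exceptional component meets $\{R < 0\}$.

\begin{lemma} \label{lem:derivative}
Assume that $V$ is differentiable at $\sigma \in (0,1)$ and that no component of $\Sigma(\Omega_\sigma)$ is exceptional. Then
\[
2\pi (1 - \sigma^2) V'(\sigma) \geq \sum_\Gamma \length(\Gamma)^2,
\]
where $\Gamma$ ranges over the components of $\partial W(\Omega_\sigma)$.
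\end{lemma}

\begin{proof}
Let $E \supset \Omega_\sigma$ be admissible and such that $E \setminus \Omega_\sigma$ is a bounded subset of $N$. We claim that
\begin{equation} \label{eq:comparison}
F_\sigma(\Omega_\sigma) \leq F_{\sigma+\tau}(E) + \int_\sigma^{\sigma+\tau} V \qquad \text{for } 0 < \tau < 1 - \sigma.
\end{equation}
Take a partition $\sigma = s_0 < \dots < s_m = \sigma + \tau$ and let $E_i = E \cap \Omega_{s_i}$. The set $E_{i+1} \cup \Omega_{s_i}$ is a competitor for $\Omega_{s_i}$, and $E_{i+1} \cap \Omega_{s_i} = E_i$. By \eqref{eq:submodular},
\[
F_{s_i}(E_i) \leq F_{s_i}(E_{i+1}) \leq F_{s_{i+1}}(E_{i+1}) + (s_{i+1} - s_i) V(s_{i+1}).
\]
In the same way, $F_{s_m}(E_m) \leq F_{s_m}(E)$. Since $E_0 = \Omega_\sigma$, the claim follows upon summing and refining the partition.

Write $\sigma = \cos\theta$. Let $\Sigma$ be the union of the components of $\Sigma(\Omega_\sigma)$ that meet $S$, with normal $\nu$ pointing out of $\Omega_\sigma$. Let $f \geq 0$ be smooth with compact support in $\Sigma$. There is a compactly supported vector field tangent to $\partial N$ with normal component $f$ along $\Sigma$ that vanishes along the other components and whose flow enlarges $\Omega_\sigma$. Let $E_\tau$ be the image of $\Omega_\sigma$ at time $\tau$. The first and second variation formulae \cite{RS, Li} give
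\[
\wet(E_\tau) = V(\sigma) + \frac{\tau}{\sin\theta} \int_{\partial\Sigma} f + o(\tau), \qquad F_\sigma(E_\tau) = F_\sigma(\Omega_\sigma) + \frac{\tau^2}{2} Q(f) + o(\tau^2),
\]
where
\begin{equation} \label{eq:Q}
Q(f) = \int_\Sigma \big( |\nabla f|^2 - P f^2 \big) + \int_{\partial\Sigma} \Big( \kappa - \frac{H}{\sin\theta} \Big) f^2 \leq G(f) - \frac12 \int_\Sigma (R + |A|^2) f^2.
\end{equation}
We insert $E_\tau$ in \eqref{eq:comparison}. The terms of order $0$ and $1$ in $\tau$ cancel, and those of order $2$ give
\begin{equation} \label{eq:derivative}
V'(\sigma) \geq \frac{2}{\sin\theta} \int_{\partial\Sigma} f - Q(f).
\end{equation}
By approximation, and since $Q(|f|) = Q(f)$, this holds for all Lipschitz $f$ with compact support.

Let $\Sigma_1, \dots, \Sigma_m$ be distinct components of $\Sigma$. On $\Sigma_i$, choose $\varphi_i$ for which \eqref{eq:exceptional} fails and $f_{i,j}$ as in Lemma \ref{lem:test}. By \eqref{eq:Q} and Fatou's lemma,
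\[
\limsup_{j \to \infty} Q(f_{i,j} + \varphi_i) \leq 2\pi - \frac12 \int_{\Sigma_i} (R + |A|^2) - 2 \int_{\Sigma_i} P \varphi_i + Q(\varphi_i) \leq 2\pi.
\]
Using $f = \sum_i c_i (f_{i,j} + \varphi_i)$ with $c_i > 0$ in \eqref{eq:derivative} and letting $j \to \infty$, we find
\[
V'(\sigma) \geq \sum_{i=1}^m \Big( \frac{2 c_i}{\sin\theta} \length(\partial\Sigma_i) - 2\pi c_i^2 \Big).
\]
In particular, these lengths are finite. Take $c_i = \length(\partial\Sigma_i)/(2\pi\sin\theta)$. The assertion follows because $\length(\partial\Sigma_i)^2 \geq \sum_{\Gamma \subset \partial\Sigma_i} \length(\Gamma)^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:boundary} for planes}

Let $S$ be a flat plane. Fix $x_0 \in S$ and $p \in \inte N$, and let $B$, $v$, and $g_t$ be as in Lemma \ref{lem:perturb}.

Let $D \subset N$ be a compact set of finite perimeter that contains a neighborhood of $\spt v$. Given a bounded set $\Omega \subset N$ of finite perimeter, we apply \eqref{eq:minimizing} to $\Omega \setminus D$. Since $g_t \leq g$, with equality outside $\spt v$, we obtain
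\[
\area_{g_t}(W(\Omega)) \leq \area_{g_t}(\Sigma(\Omega)) + \area_g(\partial^* D).
\]
Thus \eqref{eq:almost} holds in $(N,g_t)$ with $\Omega_* = \emptyset$. Fix $t$ and let $\Omega_\sigma$ and $V$ be given by Lemma \ref{lem:family} for this metric.

We claim that $\Sigma(\Omega_\sigma)$ has an exceptional component for values of $\sigma$ arbitrarily close to $1$. By Lemma \ref{lem:compactness}, $\bigcup_\sigma \Omega_\sigma$ is a $1$-minimizer. Since $H_{g_t}(x_0) > 0$, it contains a neighborhood of $S$ by Lemma \ref{lem:regularity}. By Lemma \ref{lem:compactness} again, there is $\sigma_0 < 1$ such that $\Omega_\sigma$ contains a neighborhood of $S \cap \spt v$ for all $\sigma \geq \sigma_0$. For such $\sigma$, we have $0 < V(\sigma) \leq \area_g(W(\Omega_\sigma)) < \infty$ and $g_t = g$ along $\partial W(\Omega_\sigma)$.

Suppose that the claim fails. Increasing $\sigma_0$, we may then apply Lemma \ref{lem:derivative} at almost every $\sigma \in (\sigma_0,1)$. The components of $\partial W(\Omega_\sigma)$ have finite length and hence are closed. Since $S \setminus W(\Omega_\sigma)$ has infinite area, Lemma \ref{lem:iso} gives
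\[
(1 - \sigma^2) V'(\sigma) \geq \frac{1}{2\pi} \sum_\Gamma \length(\Gamma)^2 \geq 2 V(\sigma).
\]
As $\log V$ is non-decreasing, we may integrate this to
\[
V(\sigma) \geq V(\sigma_0) \, \frac{1 - \sigma_0}{1 + \sigma_0} \, \frac{1 + \sigma}{1 - \sigma}.
\]
This contradicts $\int_0^1 V < \infty$ and proves the claim.

We thus find $t_j \searrow 0$, $\sigma_j \nearrow 1$, and $\sigma_j$-minimizers $\Omega_j$ in $(N,g_{t_j})$ such that $\Sigma(\Omega_j)$ has an exceptional component $\Sigma_j$. Each $\Sigma_j$ contains a point $p_j \in B$. Comparison with a slightly larger ball bounds $\area(\Sigma_j \cap B)$ independently of $j$. Moreover, $R_{g_{t_j}} \geq -C t_j$ in $B$ and $R_{g_{t_j}} \geq 0$ elsewhere. From \eqref{eq:exceptional} with $\varphi = 0$, we conclude that
\begin{equation} \label{eq:small}
\int_{\Sigma_j} \big( |R_{g_{t_j}}| + |A|^2 \big) \to 0.
\end{equation}

Pass to a subsequence such that $p_j \to p' \in \bar B$ and $\Omega_j$ converges to a $1$-minimizer $\Omega$ in $(N,g)$. Let $\Sigma$ be the component of $\Sigma(\Omega)$ through $p'$. By Lemma \ref{lem:regularity}, $\Sigma$ is complete, has no boundary, and lies in $\inte N$. By Lemma \ref{lem:compactness}, every compact connected piece of $\Sigma$ that contains $p'$ is a smooth limit of pieces of $\Sigma_j$. By \eqref{eq:small}, $R = 0$ and $A = 0$ along $\Sigma$. Passing to the limit in \eqref{eq:exceptional}, we also obtain
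\[
2 \int_\Sigma P \varphi \leq \int_\Sigma \big( |\nabla\varphi|^2 - P \varphi^2 \big) \quad \text{for all } \varphi \in C_c^\infty(\Sigma).
\]
Replacing $\varphi$ by $\pm\varepsilon\varphi$ and letting $\varepsilon \searrow 0$ shows that $P = 0$. By \eqref{eq:Gauss}, $\Sigma$ is flat.

The point $p$ was arbitrary and $B$ was arbitrarily small. Hence $R = 0$ on $N$, and Lemma \ref{lem:criterion} applies to $\inte N$. \qed

\section{Proof of Theorem \ref{thm:boundary} for cylinders}

We scale the metric so that $S = \mathbb{S}^1 \times \R$ has circumference $2\pi$. A \emph{compressing disk} is an immersed disk that meets the boundary of the ambient manifold only along its own boundary, which is an embedded, non-contractible curve in $S$.

Our first step is a lower bound for the area of such disks. It was suggested by the systolic inequalities of S.~Brendle and P.-K.~Hung \cite{BH}, which we do not use.

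\begin{lemma} \label{lem:disks}
Every compressing disk in $(N,g)$ has area at least $\pi/6$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a compressing disk. Then $\pi_1(S) \to \pi_1(N)$ is trivial, so that $S \cup \Delta$ lifts to the universal cover. The lift of $S$ satisfies \eqref{eq:minimizing}. Indeed, if $\tilde\Omega$ is a bounded set of finite perimeter in the cover and $\Omega$ is its projection, then
\[
\area(W(\tilde\Omega)) \leq \area(W(\Omega)) \leq \area(\Sigma(\Omega)) \leq \area(\Sigma(\tilde\Omega)).
\]
We may therefore assume that $N$ is simply connected.

Let $W_*$ be one of the two components of $S \setminus \partial\Delta$. Then $\Delta + W_*$ is a locally finite cycle modulo $2$ in the simply connected manifold $N^+$ of Appendix \ref{sec:minimizers}. Let $\Omega_*$ be the set of points that can be joined to the collar of $S$ by a path that crosses this cycle transversely an odd number of times. This set is admissible, $W(\Omega_*) = W_*$, and $a = \area(\Sigma(\Omega_*)) \leq \area(\Delta)$. Applying \eqref{eq:minimizing} to $\Omega \triangle \Omega_*$, we see that \eqref{eq:almost} holds with $b = a$.

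Let $\Omega_\sigma$ and $V$ be as in Lemma \ref{lem:family}. By \eqref{eq:bounds}, both $W(\Omega_\sigma)$ and its complement in $S$ have infinite area. It follows that $\sum_\Gamma \length(\Gamma)^2 \geq 4\pi^2$. For otherwise all components $\Gamma$ of $\partial W(\Omega_\sigma)$ would be closed and contractible, contrary to Lemma \ref{lem:iso}. There are no exceptional components because $R \geq 0$. Lemma \ref{lem:derivative} gives $V' \geq 2\pi$ almost everywhere. Using \eqref{eq:bounds} again,
\[
\pi \leq V(1/2) - V(0) \leq 4a + 2a. \qedhere
\]
\end{proof}

The next lemma combines a deformation of the kind introduced by J.~Kazdan \cite{Kazdan} with M.~Gromov's $\mu$-bubbles \cite{Gromov}. The way in which we control the area of the bubble follows J.~Zhu \cite{Zhu}.

\begin{lemma} \label{lem:band}
Let $(U,g)$ be a complete Riemannian $3$-manifold with $R \geq 0$ and weakly mean-convex boundary. Let $S$ be a component of $\partial U$ that is diffeomorphic to the cylinder. Let $Z \subset U$ be a compact embedded annulus that meets $\partial U$ transversely, with $Z \cap \partial U = \partial Z$, and such that $Z \cap S$ is a single non-contractible curve. Assume that $\area(Z) < 1/4$ and that every compressing disk has area at least $1/2$. Then $(U,g)$ is flat and $\partial U$ is totally geodesic.
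\end{lemma}

\begin{proof}
Suppose not. We first make the scalar curvature positive along $Z$. For a compactly supported symmetric $2$-tensor $k$, let $\dot R$ and $\dot H$ be the derivatives at $s = 0$ of the scalar curvature and the boundary mean curvature of $g + sk$. By the first variation formula for the Einstein--Hilbert action with boundary term,
\[
I := \int_U \dot R + 2 \int_{\partial U} \dot H = - \int_U \langle \Ric, k \rangle - \int_{\partial U} \langle \II, k \rangle.
\]
We may thus choose $k$ with $I > 0$. Let $\eta \in C_c^\infty(U)$ be non-negative, positive on $Z \cup \spt k$, and such that $\int_U \eta + 2\int_{\partial U} \eta = I$. The functional
\[
w \mapsto 4 \int_U |\nabla w|^2 + \int_U (\dot R - \eta) w + 2 \int_{\partial U} (\dot H - \eta) w
\]
does not change when a constant is added to $w$. By the Poincar\'e and trace inequalities on a connected compact region that contains $\spt\eta$, it has a minimizer among functions in $H^1_{loc}(U)$ with finite Dirichlet integral, unique up to constants. The minimizer $w$ is smooth and satisfies
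\[
8 \Delta w = \dot R - \eta \quad \text{in } U, \qquad 4 \partial_n w = \eta - \dot H \quad \text{on } \partial U.
\]
It is bounded, because truncation at its extreme values on $\spt\eta$ does not increase the functional. Let $u = 1 + sw$ and $\tilde g = u^4 (g + sk)$. By \eqref{eq:conformal},
\[
u^5 R_{\tilde g} = R u + s\eta + O(s^2), \qquad u^3 H_{\tilde g} = H u + s\eta + O(s^2),
\]
where the errors are supported in $\spt k$. For small $s > 0$, we have $R_{\tilde g} \geq 0$, $H_{\tilde g} \geq 0$, and $R_{\tilde g} > 0$ on $Z$. Since $\tilde g \to g$ uniformly as $s \searrow 0$, we may also assume that $\tilde g$ is complete and that every compressing disk has larger $\tilde g$-area than $Z$. We use this metric for the rest of the proof.

We may assume that $Z$ separates $U$. If it does not, we pass to the infinite cyclic cover obtained by cutting along $Z$. The set $S \cup Z$ lifts to this cover, and compressing disks project to compressing disks. Smoothing a multiple of the signed distance from $Z$, we obtain a proper function $\rho \in C^\infty(U)$ with $|\nabla\rho| \leq 1$ that vanishes exactly on $Z$ and changes sign there. Note that $\rho$ tends to $-\infty$ in one end of $S$ and to $+\infty$ in the other.

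Choose $\delta > 0$ such that $R > 0$ on $\{|\rho| \leq \delta\}$. Let $\beta \in C^\infty(\R)$ be odd and non-decreasing, with $\beta = 0$ near $0$ and $\beta = 1$ on $[\delta,\infty)$. For small $\varepsilon > 0$, let $T = 4/\varepsilon$ and
\[
h_0(s) = \varepsilon \beta(s) (1 - |s|/T)^{-2}, \qquad h = h_0 \circ \rho \quad \text{on } \{|\rho| < T\}.
\]
We have $|h_0'| \leq h_0^2/2$ for $\delta \leq |s| < T$ and $|h_0'| = O(\varepsilon)$ for $|s| \leq \delta$. We fix $\varepsilon$ so small that
\begin{equation} \label{eq:h}
R + \tfrac32 h^2 - 2 |\nabla h| > 0 \quad \text{on } \{|\rho| < T\}.
\end{equation}
By the direct method, there is a minimizer $\Omega$ of
\[
\Per(\Omega; \inte U) + \int_{\Omega \triangle \{\rho < 0\}} |h|
\]
among all sets with $\{\rho \leq -T\} \subset \Omega \subset \{\rho < T\}$. Comparison with $\{\rho < 0\}$ shows that $\Per(\Omega; \inte U) \leq \area(Z)$.

We check that the constraint is not active. Let $m(s) = \vol(\Omega \cap \{\rho > s\})$ and suppose that $m > 0$ on $(0,T)$. For almost every $s \in (0,T)$, comparison with $\Omega \cap \{\rho < s\}$ and the coarea formula give
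\[
\Per(\Omega; \{\rho > s\} \cap \inte U) + h_0(s) m(s) \leq \area(\Omega \cap \{\rho = s\}) \leq -m'(s).
\]
By the relative isoperimetric inequality for subsets of the compact set $\{0 \leq \rho \leq T\}$, this implies $-m' \geq c \, m^{2/3}$, so that $m(s) \geq (c(T-s)/3)^3$. It also implies $-m' \geq h_0 m$, so that $m$ decays faster than every power of $T - s$. This is a contradiction. The same argument applies to $U \setminus \Omega$ near $\{\rho = -T\}$.

By \cite[Theorem 1.1]{CEL}, the closure of $\partial\Omega \cap \inte U$ is therefore a smooth compact surface. It has mean curvature $-h$ and meets $\partial U$ orthogonally. Its boundary separates the two ends of $S$. Hence one of its components, $Y$ say, has a boundary curve that is non-contractible in $S$. The second variation with normal speed $1$ on $Y$ gives
\[
0 \leq \int_Y \big( \partial_\nu h - \Ric(\nu,\nu) - |A|^2 \big) - \int_{\partial Y} \II(\nu,\nu).
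\]
Here $\Ric(\nu,\nu) + |A|^2 = \frac12 (R + |A|^2 + h^2) - K$, $|A|^2 \geq h^2/2$, and $\II(\nu,\nu) = H - \kappa$. By the Gauss--Bonnet theorem and \eqref{eq:h},
\[
2\pi\chi(Y) \geq \frac12 \int_Y \big( R + \tfrac32 h^2 - 2|\nabla h| \big) + \int_{\partial Y} H > 0.
\]
Thus $Y$ is a compressing disk with $\area(Y) \leq \area(Z)$, a contradiction.
\end{proof}

\begin{lemma} \label{lem:collar}
A neighborhood of $S$ in $(N,g)$ is isometric to $S \times [0,\ell]$ for some $\ell > 0$.
\end{lemma}

\begin{proof}
Let $\gamma = \mathbb{S}^1 \times \{0\}$ and $x_0 \in \gamma$. We claim that the following holds when $r > 0$ is small enough. Let $\tilde g$ be a metric on $N^+$ that agrees with $g$ outside $B_r(x_0)$ and is within $r$ of $g$ in $C^4$. Let $\Sigma \subset \inte N$ be a two-sided stable minimal surface for $\tilde g$ without boundary that is properly embedded in $N$ and meets $B_r(x_0)$. Then the normal geodesics of $(N,g)$ that start on $\gamma$ reach $\Sigma$, they first do so transversely, and until then they sweep out an embedded annulus $Z$ of $\tilde g$-area less than $1/4$.

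To see this, consider such surfaces $\Sigma_i$ for a sequence $r_i \searrow 0$. Their second fundamental forms are locally uniformly bounded \cite{RST}. If $y_i \in \Sigma_i$ converge to $y \in S$, then intrinsic disks of a definite radius about $y_i$ subconverge to a minimal disk in $N$ through $y$. This disk lies in $S$ by the maximum principle. Starting at $x_0$ and proceeding along $\gamma$, we see that the normal geodesics from $\gamma$ reach $\Sigma_i$ after a time that tends to zero uniformly, and that they are almost orthogonal to $\Sigma_i$ when they first do. The first hitting time is then a smooth positive function on $\gamma$. This proves the claim.

Fix such an $r$. Let $B$, $v$, and $g_t$ be as in Lemma \ref{lem:perturb} with $\spt v \subset B_r(x_0)$, and let $g_0 = g$. We consider only $t \geq 0$ so small that the claim applies to $g_t$ and that compressing disks have $g_t$-area at least $1/2$. This is possible by Lemma \ref{lem:disks}.

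Suppose that $\Omega \subset N$ is a $1$-minimizer for $g_t$ and that $\Sigma(\Omega)$ meets $\spt v$. Let $U(\Omega)$ be the closure of the component of $N \setminus \Sigma(\Omega)$ that contains $S$. By Lemma \ref{lem:regularity}, $(U(\Omega),g_t)$ is a complete manifold with weakly mean-convex boundary. By the claim, it satisfies all hypotheses of Lemma \ref{lem:band}, provided that $R_{g_t} \geq 0$ on $U(\Omega)$.

We now construct such minimizers. Let $t > 0$ and let $D_j$ be an exhaustion of $N$ by compact sets. Let $\Omega_j$ minimize $\area_{g_t}(\Sigma(\cdot)) - \area_{g_t}(W(\cdot))$ among subsets of $D_j$. If $\Omega_j$ contained a neighborhood of $\spt v$, then \eqref{eq:minimizing} would give
\[
\area_{g_t}(\Sigma(\Omega_j)) - \area_{g_t}(W(\Omega_j)) > \area_g(\Sigma(\Omega_j)) - \area_g(W(\Omega_j)) \geq 0,
\]
and the empty set would be a better competitor. By Lemma \ref{lem:compactness}, a subsequence of $\Omega_j$ converges to a $1$-minimizer $\Omega^t$ for $g_t$ that contains no neighborhood of $\spt v$. It does contain a neighborhood of $S$, by Lemma \ref{lem:regularity} and since $H_{g_t}(x_0) > 0$. As $\spt v$ is connected, $\Sigma(\Omega^t)$ meets $\spt v$. It follows that $\Omega^t$ meets $B$. Otherwise, Lemma \ref{lem:band} would show that $(U(\Omega^t),g_t)$ is flat, whereas $R_{g_t}(x_0) > 0$.

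Let $\Omega$ be a subsequential limit of $\Omega^t$ as $t \searrow 0$. By Lemma \ref{lem:compactness}, $\Omega$ is a $1$-minimizer for $g$, it contains no neighborhood of $\spt v$, and its closure meets $\bar B \subset \spt v$. Hence $\Sigma(\Omega)$ meets $\spt v$. By Lemma \ref{lem:band}, $(U(\Omega),g)$ is flat with totally geodesic boundary. This boundary has a component besides $S$. The universal cover of $U(\Omega)$ is thus a slab in $\R^3$, and each of its two boundary planes is preserved by the deck transformations. We conclude that $U(\Omega)$ is isometric to $S \times [0,\ell]$.
\end{proof}

We can now finish the proof of Theorem \ref{thm:boundary}. Let $\Psi$ be the inward normal exponential map of $S$ and let $d_S$ be the distance from $S$. Let $L > 0$ be the supremum of all $\ell$ such that $\Psi$ is an isometric embedding of the product $S \times [0,\ell)$. Then $\Psi(S \times [0,L)) = \{d_S < L\}$, and we are done if $L = \infty$. Otherwise, $\Psi$ extends to an isometric immersion of $S \times [0,L]$ onto $\{d_S \leq L\}$. This immersion is proper, since $S$ is properly embedded and $N$ is complete. Let $S' = \Psi(S \times \{L\})$.

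If $S'$ meets $\partial N$, then $S' \subset \partial N$ by the maximum principle. If two points of $S \times \{L\}$ have the same image in $\inte N$, then the corresponding sheets of $S'$ touch from opposite sides. They are totally geodesic, so they coincide locally. The set of points that share their image with another point is then open and closed in $S \times \{L\}$. In both cases, $\{d_S \leq L\}$ is open and closed in $N$, and $(N,g)$ is flat.

In the remaining case, $S'$ is a totally geodesic boundary component of $N' = \{d_S \geq L\}$ that is isometric to $S$. We verify \eqref{eq:minimizing} for $S' \subset N'$. Let $\Omega \subset N'$ be bounded with finite perimeter and let $z$ be the $\R$-coordinate on $S$. For large $\lambda$, we apply \eqref{eq:minimizing} in $N$ to the union of $\Omega$ and
\[
\big\{ \Psi(x,s) : 0 \leq s \leq L \min\{1, 2 - |z(x)|/\lambda\} \big\}.
\]
This gives
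\[
\area(\partial^*\Omega \cap S') \leq \area(\partial^*\Omega \setminus S') + 4\pi \big( \sqrt{\lambda^2 + L^2} - \lambda \big),
\]
and the last term tends to zero as $\lambda \to \infty$. Lemma \ref{lem:collar} therefore applies to $S' \subset N'$. This contradicts the definition of $L$. \qed

\section{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lem:flatsurface}, $S$ is flat in each of the three cases. Thus $S$ is a torus, a cylinder, or a plane. If $S$ is a torus, it has least area in its isotopy class. M.~Cai and G.~Galloway \cite[Theorem 2]{CG} have shown that a complete $3$-manifold with $R \geq 0$ that contains such a two-sided torus is flat.

If $S$ is a cylinder or a plane, cut $M$ open along $S$. Each of the one or two resulting components is complete and has minimal boundary, and its boundary components satisfy \eqref{eq:minimizing}; see Appendix \ref{sec:minimizers}. By Theorem \ref{thm:boundary}, $(M,g)$ is flat.

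By \eqref{eq:Gauss}, $S$ is now totally geodesic. Its normal exponential map is a local isometry defined on the complete manifold $S \times \R$, and hence a covering. \qed

\appendix

\section{Notions of minimizers} \label{sec:minimizers}

An oriented, properly embedded surface $S \subset M$ is \emph{homologically area-minimizing} if, for every precompact open set $O \subset M$ and every integral $3$-current $T$ with support in $O$, the mass of $S + \partial T$ in $O$ is at least $\area(S \cap O)$. By approximation, it suffices to consider smooth competitors, as in \cite[Appendix A]{CEM}. If $N$ is a component of $M$ cut along $S$ and $\Omega \subset N$ is bounded with finite perimeter, then the choice $T = \pm[\Omega]$ gives \eqref{eq:minimizing}.

Now let $(N,g)$ be a complete Riemannian $3$-manifold with weakly mean-convex boundary and let $S$ be a component of $\partial N$. Attach an exterior collar to each boundary component and extend $g$ smoothly. Denote the resulting open manifold by $N^+$ and the collar of $S$ by $S^+$. Reduced boundaries $\partial^*\Omega$ and perimeters are taken in $N^+$, also in \eqref{eq:minimizing}. Sets that differ by a null set are identified.

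A set $\Omega \subset N^+$ of locally finite perimeter is \emph{admissible} if it is disjoint from $S^+$ and if each of the other collars is contained in $\Omega$ or disjoint from $\Omega$. Sets that contain a collar occur only in the proof of Lemma \ref{lem:disks}. Let $W(\Omega) = \partial^*\Omega \cap S$ and $\Sigma(\Omega) = \partial^*\Omega \setminus S$. For $\sigma \in [0,1]$ and $D \subset N$ compact, let
\begin{equation} \label{eq:energy}
\begin{aligned}
F_\sigma(\Omega;D) &= \area(\Sigma(\Omega) \cap D) - \sigma \area(W(\Omega) \cap D) \\
&= \tfrac{1+\sigma}{2} \Per(\Omega \cup S^+; D) + \tfrac{1-\sigma}{2} \Per(\Omega; D) - \tfrac{1+\sigma}{2} \area(S \cap D).
\end{aligned}
\end{equation}
By the second expression, $F_\sigma$ inherits from the perimeter both lower semicontinuity and the inequality
\begin{equation} \label{eq:submodular}
F_\sigma(\Omega \cap \Omega'; D) + F_\sigma(\Omega \cup \Omega'; D) \leq F_\sigma(\Omega; D) + F_\sigma(\Omega'; D).
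\end{equation}
The same inequality holds for the total energies used in Section \ref{sec:capillary}. An admissible set $\Omega$ is a \emph{$\sigma$-minimizer} in a relatively open set $O \subset N$ if $F_\sigma(\Omega;D) \leq F_\sigma(\Omega';D)$ whenever $D \subset O$ is compact and $\Omega'$ is admissible with $\Omega \triangle \Omega' \subset D$. We omit $O$ when $O = N$. For a minimizer, we identify $\Sigma(\Omega)$ with its closure.

The following regularity statements are known. Regularity at the contact line is due to J.~Taylor \cite{Taylor}; see also the work of G.~De~Philippis and F.~Maggi \cite{DM}. A Riemannian version, which allows for a volume term, is \cite[Theorem 1.1]{CEL}.

\begin{lemma} \label{lem:regularity}
Let $\Omega$ be a $\sigma$-minimizer. Then $\Sigma(\Omega)$ is a smooth, properly embedded, two-sided stable minimal surface. Each component of $\partial N \setminus S$ is a component of $\Sigma(\Omega)$ or disjoint from it.
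\begin{enumerate}[(i)]
\item If $\sigma < 1$, then $\partial\Sigma(\Omega) = \Sigma(\Omega) \cap S = \partial W(\Omega)$, and $\Sigma(\Omega)$ meets $S$ at the angle $\arccos\sigma$, measured inside $\Omega$.
\item If $\sigma = 1$, then $\Sigma(\Omega)$ has no boundary and is disjoint from $S$. If, in addition, $S$ is not minimal, then $\Omega$ contains a neighborhood of $S$ in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
See \cite[\S 37]{Simon} for regularity in $\inte N$ and the references above for (i). Near a component of $\partial N \setminus S$, either $\Omega$ or its complement minimizes perimeter with the collar as an obstacle. If $\sigma = 1$, the same holds for $\Omega \cup S^+$ near $S$. The boundary of such a set is of class $C^{1,1}$; see \cite[Regularity Theorem 1.3]{HI}. Near a point of contact, it is the graph over $\partial N$ of a non-negative supersolution of the minimal surface equation. Since $H \geq 0$, the zero function is a subsolution. By the strong maximum principle, the contact set is open and closed in the boundary component, and $H = 0$ on it.
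\end{proof}

The compactness theorem is also standard; cf.~\cite[Theorem 2.9]{DM}. We indicate the proof because we need it up to $\sigma = 1$.

\begin{lemma} \label{lem:compactness}
Let $g_j \to g$ locally smoothly and $\sigma_j \to \sigma$ in $[0,1]$. Let $\Omega_j$ be a $\sigma_j$-minimizer for $g_j$ in $O_j$, where the sets $O_j$ exhaust $N$ and all $\Omega_j$ contain the same collars. A subsequence converges in $L^1_{loc}$ to a $\sigma$-minimizer $\Omega$ for $g$, and the following hold.
\begin{enumerate}[(i)]
\item $\Sigma(\Omega_j) \to \Sigma(\Omega)$ locally smoothly and with multiplicity one in $\inte N$.
\item If $\sigma < 1$, then $W(\Omega_j) \to W(\Omega)$ in $L^1_{loc}(S)$.
\item If $\Omega$ contains a neighborhood in $N$ of a compact set $D \subset S \cup \inte N$, then so does $\Omega_j$ for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Comparison with balls gives local perimeter bounds and hence a convergent subsequence. In view of \eqref{eq:energy}, the usual cut-and-paste argument shows that $\Omega$ is a $\sigma$-minimizer and that the energies converge on almost every ball. Allard's theorem gives (i). If $\sigma < 1$, both perimeters in \eqref{eq:energy} have positive coefficients and are lower semicontinuous, so each of them converges. Taking their difference gives (ii).

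For (iii), let $x$ be close to $D$ and let $m(r) = \vol(N \cap B_r(x) \setminus \Omega_j)$. Since $\sigma_j \geq 0$, comparison with $\Omega_j \cup (N \cap B_r(x))$ gives $\area(\Sigma(\Omega_j) \cap B_r(x)) \leq m'(r)$ for almost every small $r$. By the relative isoperimetric inequality, $m^{2/3} \leq C m'$. Thus either $\Omega_j$ contains a neighborhood of $x$ in $N$, or $m(r) \geq c r^3$ for all $r \leq r_0$. The constants $c, r_0 > 0$ do not depend on $j$ or $x$. For large $j$, convergence in $L^1_{loc}$ excludes the second alternative.
\end{proof}

\end{document}
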